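\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\newcommand{\qbinom}{\genfrac{[}{]}{0pt}{}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ssl}{\mathfrak{sl}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\hR}{\hat{R}}
\newcommand{\Raff}{\hat{R}^{\mathrm{aff}}}
\newcommand{\bt}{\bar{t}}

\title{Yang--Baxterization and Quantum Affine Algebras:\\ Irreducible Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

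\begin{document}
\maketitle

\begin{abstract}
Let $V$ be a finite-dimensional irreducible $U_q(\fg)$-module, where $\fg$ is any simple Lie algebra and $q$ is not a root of unity. We prove that the braiding on $V\otimes V$ admits a Yang--Baxterization if and only if $V$ extends to a module over an untwisted or twisted quantum affine algebra, and that every Yang--Baxterization is an affine $R$-matrix. No symmetry, convergence, or unitarity is assumed. As an application, for transcendental $q$ and for positive $q\neq 1$ we find all regular $U_q(\ssl_2)$-invariant $R$-matrices of arbitrary spin: the nontrivial ones are the fused, Temperley--Lieb, and Izergin--Korepin solutions.
\end{abstract}

\section{Introduction}

\subsection{Summary}

Let $\fg$ be a complex simple Lie algebra and $V$ a finite-dimensional irreducible module over the quantum group $U_q(\fg)$. The universal $R$-matrix provides the \emph{braiding} $\sigma\in\End(V\otimes V)$, which satisfies
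\[
\sigma_{12}\sigma_{23}\sigma_{12}=\sigma_{23}\sigma_{12}\sigma_{23}.
\]
This relation is enough for the construction of link invariants. An integrable lattice model requires more, namely a solution of the \emph{Yang--Baxter equation with a spectral parameter}
\begin{equation}\label{eq:YB}
\hR_{12}(z)\hR_{23}(zw)\hR_{12}(w)=\hR_{23}(w)\hR_{12}(zw)\hR_{23}(z).
\end{equation}
The problem of including a given constant solution into such a family, so that $\hR(0)=\sigma$, was put forward by Jones~\cite{Jo} under the name of \emph{Baxterization}.

Two constructions are classical. The first applies when $V$ extends to a module over a quantum affine algebra, and produces $\hR(z)$ as the intertwiner
\begin{equation}\label{eq:intro-int}
\Raff(z)\colon\ V(z)\otimes V(1)\longrightarrow V(1)\otimes V(z),
\end{equation}
see~\cite{Dr,FR,Ji1,Ji2}. The tensor product graph method of~\cite{DGZ,ZGB} evaluates this intertwiner in many cases. The second construction is the \emph{Yang--Baxterization} of~\cite{GWX}. It makes no reference to affine algebras, and builds $\hR(z)$ from powers of $\sigma$ when $\sigma$ has few eigenvalues.

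Outside type $A$, many irreducible modules have no affine extension. This leaves two questions. Can the braiding on such a module be Baxterized by other means? When an extension does exist, are there any solutions besides~\eqref{eq:intro-int}? To our knowledge, neither has been answered in general. The closest results are due to Bytsko~\cite{By}, who studied the related problem of listing all $U_q(\ssl_2)$-invariant solutions that are \emph{regular}, that is, pass through the identity operator. He obtained the list for generic $q$ and spins at most $3/2$, together with restrictions for higher spins. The undeformed version of that problem goes back to~\cite{Ke} and is not considered here. A recent theorem~\cite{SSI} characterizes the Hamiltonians of regular solutions by a cubic equation, the Reshetikhin condition, but does not list them.

Our starting point is the work of Martin and Tsymbaliuk~\cite{MT} on the first fundamental representations in classical types. They compute the braiding from its triangular form $\Theta\circ\widetilde f\circ\tau$, Yang--Baxterize it, and then identify the result with~\eqref{eq:intro-int} by checking that it intertwines the single affine generator $f_0$. We show that this last step never fails, provided that $f_0$ is not prescribed in advance. The triangularity of $\Theta$ lets one read off the affine generators from the Yang--Baxterization itself.

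This answers both questions in the negative, for all $\fg$ and $V$ and all $q$ which are not roots of unity. By Theorem~\ref{thm:main}, a formal power series solution of~\eqref{eq:YB} with $\hR(0)=\sigma$ is either a scalar multiple of $\sigma$ or has the form
\[
\hR(z)=\varphi(z)\Raff\bigl(z^d\bigr),\qquad \varphi(z)\in 1+z\BC[[z]],\quad d\geq 1,
\]
for an extension of $V$ to an untwisted or twisted quantum affine algebra. From this we deduce the solution of Bytsko's problem for every spin, when $q$ is positive or transcendental (Theorem~\ref{thm:sl2}).

The proof has three ingredients. First, the constant terms of~\eqref{eq:YB} in $w$ and in $z$ force $\hR(z)$ to commute with $U_q(\fg)$. Second, the extremal matrix coefficients of the first correction to $\sigma$ are two operators $E$, $F$ on $V$ which $\hR(z)$ intertwines in the same way as $e_0$, $f_0$. Third, the same correction forces $[E,F]\neq 0$, and the finite-dimensionality of $V$ then produces an affine Cartan matrix. Recovering Chevalley generators from matrix coefficients of a \emph{known} $R$-matrix is standard in the FRT formalism~\cite{DF,FRT}; here it is done for an unknown one.

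Two things are left aside. We list the highest weights that admit an affine extension only for $\fg=\ssl_2$. For other $\fg$, our result on regular solutions (Theorem~\ref{thm:mf}) needs additional hypotheses.

\subsection{Outline}

The paper is organized as follows:
\begin{itemize}\itemsep=0pt
\item In Section~\ref{sec:notation}, we recall the braiding and introduce matrix coefficients of operators on $V\otimes V$. The extremal ones are studied in Proposition~\ref{prop:extremal}.
\item In Section~\ref{sec:affine}, we define affinizations of $V$, recall their $R$-matrices, and prove the uniqueness statement of Proposition~\ref{prop:unique}. The case $\fg=\ssl_2$ is made explicit in Proposition~\ref{prop:sl2-aff}.
\item In Section~\ref{sec:baxter}, we state and prove the main result, Theorem~\ref{thm:main}.
\item In Section~\ref{sec:regular}, we apply it to regular $R$-matrices, see Theorems~\ref{thm:mf} and~\ref{thm:sl2}.
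\end{itemize}

\section{Notations and definitions}\label{sec:notation}

The ground field is $\BC$, and $q\in\BC^\times$ is never a root of unity. We write $[m]=(q^m-q^{-m})/(q-q^{-1})$.

\subsection{Finite quantum groups}

Let $\alpha_1,\dots,\alpha_\ell$ be the simple roots of $\fg$, $\varpi_1,\dots,\varpi_\ell$ the fundamental weights, and $Q$ the root lattice with its usual partial order. The invariant form is scaled so that short roots have square length~$2$, and $q_i=q^{(\alpha_i,\alpha_i)/2}$. The algebra $U=U_q(\fg)$ has generators $e_i$, $f_i$, $K_i^{\pm1}$ and coproduct
\[
\Delta(e_i)=e_i\otimes 1+K_i\otimes e_i,\qquad \Delta(f_i)=1\otimes f_i+f_i\otimes K_i^{-1},\qquad \Delta(K_i)=K_i\otimes K_i,
\]
as in~\cite{Ja}. For $\beta\in Q$, the element $K_\beta$ acts on vectors of weight $\nu$ by $q^{(\beta,\nu)}$.

Fix a dominant weight $\lambda\neq 0$. Let $V=L(\lambda)=\bigoplus_\nu V[\nu]$ be the irreducible type~$1$ module with highest weight vector $v_0$. Every $e_i$ and $f_i$ acts on $V$ by a nonzero operator. The letters $x$, $x'$ denote weight vectors of $V$, with weights $|x|$, $|x'|$. The letters $y$, $y'$ denote covectors supported on a single weight space, and $|y|=\nu$ means that $y\in V[\nu]^*$. Let $v_0^*\in V[\lambda]^*$ be dual to $v_0$.

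For a weight $\nu$ of $V$, define $\sK_\nu\in\End(V)$ by $\sK_\nu x=q^{(\lambda,\lambda)-(\nu,|x|)}x$. The exponent is an integer, and
\begin{equation}\label{eq:KK}
\sK_\nu^{-1}\sK_{\nu'}=K_{\nu-\nu'}.
\end{equation}
Let $\Theta=\sum_{\gamma\geq0}\Theta_\gamma$, with $\Theta_\gamma\in U^-_{-\gamma}\otimes U^+_\gamma$, be the canonical element of the Hopf pairing. Thus $\Theta_0=1\otimes1$ and $\Theta_{\alpha_i}=\theta_i\,f_i\otimes e_i$, where $\theta_i=q_i^{-1}-q_i$. By~\cite[Chapter~7]{Ja}, the \emph{braiding}
\begin{equation}\label{eq:sigma}
\sigma(x\otimes x')=\Theta\bigl(\sK_{|x|}x'\otimes x\bigr)
\end{equation}
is a $U$-module automorphism of $V\otimes V$ satisfying the braid relation. In particular,
\begin{equation}\label{eq:sigma-top}
\sigma(v_0\otimes x)=\sK_\lambda x\otimes v_0 .
\end{equation}
An operator on $V\otimes V$ is called \emph{normalized} if it fixes $v_0\otimes v_0$.

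We shall use the following standard fact twice.

\begin{Lemma}\label{lem:ad}
Let $e$, $f$, $K$ define a $U_{q'}(\ssl_2)$-action on $V$, where $q'$ is not a root of unity. Suppose that a nonzero $T\in\End(V)$ commutes with $e$, and that $KTK^{-1}=(q')^{m}T$ with $m\in\BZ$. Then $m\geq0$ and
\[
\sum_{k=0}^{m+1}(-1)^k\qbinom{m+1}{k}_{q'}f^{m+1-k}\,T f^k=0 .
\]
\end{Lemma}

\begin{proof}
The formulas $\ad(e)T=(eT-Te)K^{-1}$, $\ad(f)T=fT-K^{-1}TKf$, $\ad(K)T=KTK^{-1}$ make $\End(V)$ a finite-dimensional $U_{q'}(\ssl_2)$-module. In it, $T$ is a highest weight vector of weight $m$. Hence $m\geq0$ and $\ad(f)^{m+1}T=0$, which expands to the stated identity.
\end{proof}

\subsection{Matrix coefficients}

For $X\in\End(V\otimes V)$, define operators on $V$ by
\[
t_{y,x}(X)\,x'=(1\otimes y)X(x\otimes x'),\qquad \bt_{y,x}(X)\,x'=(y\otimes 1)X(x'\otimes x),\qquad A(X)=t_{v_0^*,v_0}(X).
\]
If $X$ preserves weights, then $t_{y,x}(X)$ and $\bt_{y,x}(X)$ shift weights by $|x|-|y|$. The next lemma is immediate from~\eqref{eq:sigma}.

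\begin{Lemma}\label{lem:triangular}\quad
\begin{enumerate}\itemsep=0pt
\item[$(a)$] $t_{y,x}(\sigma)=0$ unless $|y|\geq|x|$, and $\bt_{y,x}(\sigma)=0$ unless $|y|\leq|x|$.
\item[$(b)$] If $|y|=|x|$, then $t_{y,x}(\sigma)=\bt_{y,x}(\sigma)=y(x)\sK_{|x|}$.
\item[$(c)$] If $|y|=|x|+\alpha_i$, then $t_{y,x}(\sigma)=\theta_i\,y(e_ix)f_i\sK_{|x|}$. If $|y|=|x|-\alpha_i$, then $\bt_{y,x}(\sigma)=\theta_i\,y(f_ix)e_i\sK_{|x|}$.
\item[$(d)$] $t_{v_0^*,x}\bigl(\sigma^{-1}\bigr)=v_0^*(x)\sK_\lambda^{-1}$. In particular, $A\bigl(\sigma^{\pm1}\bigr)=\sK_\lambda^{\pm1}$.
\end{enumerate}
\end{Lemma}

Now let $X\in\End_U(V\otimes V)$, and omit it from the notation. Commutation with $\Delta(e_i)$ and $\Delta(f_i)$ gives
\begin{gather}
t_{y,e_ix}+t_{y,K_ix}\,e_i=e_i\,t_{y,x}+K_i\,t_{ye_i,x},\label{eq:te}\\
t_{y,x}\,f_i+t_{y,f_ix}\,K_i^{-1}=t_{yf_i,x}+f_i\,t_{yK_i^{-1},x},\label{eq:tf}\\
\bt_{y,f_ix}+\bt_{y,K_i^{-1}x}\,f_i=f_i\,\bt_{y,x}+K_i^{-1}\,\bt_{yf_i,x}.\label{eq:btf}
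\end{gather}
Here $ye_i=y\circ e_i$ and $yf_i=y\circ f_i$ have weights $|y|-\alpha_i$ and $|y|+\alpha_i$.

We call $\gamma\in Q$ a \emph{shift} of $X$ if $t_{y,x}\neq0$ for some $x$, $y$ with $|x|-|y|=\gamma$. Since $y'(t_{y,x}x')=y(\bt_{y',x'}x)$, it is equivalent to ask that $\bt_{y',x'}\neq0$ for some $x'$, $y'$ with $|x'|-|y'|=-\gamma$.

\begin{Proposition}\label{prop:extremal}
Let $X\in\End_U(V\otimes V)$ be nonzero with $X(v_0\otimes v_0)=0$, and let $\beta$ be a shift of $X$ of maximal height.
\begin{enumerate}\itemsep=0pt
\item[$(a)$] If $|x|-|y|=\beta$, then $F_{y,x}=\sK_{|x|}^{-1}\,t_{y,x}$ commutes with all $e_i$.
\item[$(b)$] If $|x|-|y|=-\beta$, then $E_{y,x}=\bt_{y,x}\,\sK_{|x|}^{-1}$ commutes with all $f_i$.
\item[$(c)$] $\beta$ is dominant and nonzero. In particular, $(\beta,\lambda)>0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
As $\beta+\alpha_i$ is not a shift, the two outer terms of~\eqref{eq:te} vanish. This leaves $q^{(\alpha_i,|x|)}t_{y,x}e_i=e_it_{y,x}$, which is~(a). In the same way,~\eqref{eq:btf} becomes $q^{-(\alpha_i,|x|)}\bt_{y,x}f_i=f_i\bt_{y,x}$, which is~(b).

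Lemma~\ref{lem:ad}, applied to a nonzero $F_{y,x}$, shows that $\beta$ is dominant. Suppose that $\beta=0$. Then $\sK_\lambda^{-1}A(X)$ preserves weights and commutes with all $e_i$. The one-dimensional lowest weight space generates $V$ under the $e_i$, so this operator is a scalar. It kills $v_0$, hence $A(X)=0$. Since $v_0^*f_i=0$, equation~\eqref{eq:tf} gives inductively $t_{v_0^*,x}=0$ for all $x$. The covectors $v_0^*e_{i_1}\cdots e_{i_k}$ span $V^*$, so~\eqref{eq:te} then gives $t_{y,x}=0$ for all $x$, $y$. Thus $X=0$, a contradiction.

Finally, a nonzero dominant weight is a strictly positive combination of all simple roots, so $(\beta,\lambda)>0$.
\end{proof}

\section{$R$-matrices with a spectral parameter}\label{sec:affine}

\subsection{Affinizations}

For nonzero $\beta\in Q$, put $\alpha_0=-\beta$, $q_0=q^{(\beta,\beta)/2}$, and
\[
\hat C_\beta=(c_{ij})_{i,j=0}^{\ell},\qquad c_{ij}=\frac{2(\alpha_i,\alpha_j)}{(\alpha_i,\alpha_i)} .
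\]
Suppose that $\hat C_\beta$ is a generalized Cartan matrix. Then $\beta$ is dominant, so that
\begin{equation}\label{eq:delta}
\alpha_0+b_1\alpha_1+\dots+b_\ell\alpha_\ell=0\qquad\text{with}\quad b_i\in\BZ_{>0}.
\end{equation}
Being indecomposable, $\hat C_\beta$ is therefore of affine type~\cite[Corollary~4.3]{Ka}. Let $U'_q(\hat C_\beta)$ be the corresponding quantum affine algebra. It is generated by $e_i$, $f_i$ and commuting $K_i^{\pm1}$, $0\leq i\leq \ell$, subject to the quantum Serre relations and
\begin{equation}\label{eq:DJ}
K_ie_jK_i^{-1}=q^{(\alpha_i,\alpha_j)}e_j,\qquad K_if_jK_i^{-1}=q^{-(\alpha_i,\alpha_j)}f_j,\qquad [e_i,f_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}} .
\end{equation}

\begin{Definition}
An \emph{affinization} of $V$ is a triple $(\beta,E,F)$, with $\beta$ as above and $E,F\in\End(V)$, such that
\[
e_0\mapsto E,\qquad f_0\mapsto F,\qquad K_0\mapsto K_\beta^{-1}
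\]
extends the $U$-action on $V$ to a $U'_q(\hat C_\beta)$-action.
\end{Definition}

\begin{Remark}\label{rem:table}
The matrices $\hat C_\beta$ correspond to affine Dynkin diagrams with a node of label $1$ whose removal leaves the diagram of $\fg$. By the tables in~\cite[Chapter~4]{Ka}, these are the untwisted diagram of $\fg$ and the following ones (with $B_1=A_1$, $D_3=A_3$):
\[
B_\ell\subset A^{(2)}_{2\ell},\qquad B_\ell\subset D^{(2)}_{\ell+1},\qquad C_\ell,D_\ell\subset A^{(2)}_{2\ell-1},\qquad F_4,C_4\subset E_6^{(2)},\qquad G_2,A_2\subset D_4^{(3)} .
\]
\end{Remark}

The next lemma is a case of the known irreducibility under the affine Borel subalgebra, cf.~\cite{Bo}. We include a short proof.

\begin{Lemma}\label{lem:borel}
Given an affinization, any nonzero weight-graded subspace $M\subset V$ stable under $e_0,e_1,\dots,e_\ell$ equals $V$.
\end{Lemma}

\begin{proof}
Fix $0\leq i\leq\ell$, and let $s_i$ be the reflection in $\alpha_i$. If $(\nu,\alpha_i)<0$, then a power of $e_i$ maps $V[\nu]$ bijectively onto $V[s_i\nu]$, so $\dim M[\nu]\leq\dim M[s_i\nu]$. Hence
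\[
\sum_\nu(\nu,\alpha_i)\dim M[\nu]\geq0,
\]
with equality only if the character of $M$ is $s_i$-invariant. By~\eqref{eq:delta}, equality holds for all $i$. Now $M$ contains $v_0$, so it contains the lowest weight space, which generates $V$ under $e_1,\dots,e_\ell$.
\end{proof}

\subsection{Affine $R$-matrices}

Let $V(z)$ be the module in which $e_0$, $f_0$ act by $zE$, $z^{-1}F$. A $U$-linear operator $\hR(z)$ is an intertwiner $V(z^d)\otimes V(1)\to V(1)\otimes V(z^d)$ precisely when
\begin{gather}
\hR(z)\bigl(z^d\,E\otimes1+K_\beta^{-1}\otimes E\bigr)=\bigl(E\otimes1+z^d\,K_\beta^{-1}\otimes E\bigr)\hR(z),\label{eq:intE}\\
\hR(z)\bigl(F\otimes K_\beta+z^d\,1\otimes F\bigr)=\bigl(z^d\,F\otimes K_\beta+1\otimes F\bigr)\hR(z).\label{eq:intF}
\end{gather}
The existence of such an operator is classical.

\begin{Theorem}[\cite{Dr,FR}]\label{thm:exist}
For any affinization of $V$, there is a normalized $\Raff(z)\in\End_U(V\otimes V)[[z]]$ with $\Raff(0)=\sigma$ which satisfies~\eqref{eq:YB}, as well as~\eqref{eq:intE} and~\eqref{eq:intF} with $d=1$.
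\end{Theorem}

Up to a scalar series, $\Raff(z)$ is given by~\eqref{eq:sigma} with $\Theta$ replaced by its affine counterpart, see~\cite[Chapters~4 and~32]{Lu}. For the nondegeneracy of the Hopf pairing at a complex $q$ which is not a root of unity, see~\cite{Ta}. We need uniqueness in the following form, cf.~\cite{Ji2}.

\begin{Proposition}\label{prop:unique}
Given an affinization and $d\geq1$, the only normalized solution of~\eqref{eq:intE} in $\End_U(V\otimes V)((z))$ is $\Raff(z^d)$.
\end{Proposition}

\begin{proof}
Suppose that there are two, and let $X$ be the lowest nonzero coefficient of their difference. Then $X(v_0\otimes v_0)=0$ and $X(K_\beta^{-1}\otimes E)=(E\otimes1)X$. The latter reads
\[
q^{-(\beta,|x|)}\,t_{y,x}(X)E=E\,t_{y,x}(X),
\]
so every $\sK_{|x|}^{-1}t_{y,x}(X)$ commutes with $E$. By Proposition~\ref{prop:extremal}, one of these operators is nonzero, has nonzero weight, and commutes with $e_1,\dots,e_\ell$ as well. It is nilpotent, so its kernel contradicts Lemma~\ref{lem:borel}.
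\end{proof}

\begin{Corollary}\label{cor:rational}
The series $\Raff(z)$ is a rational function, and $\Raff(z)\Raff(z^{-1})=1$.
\end{Corollary}

\begin{proof}
It is the unique solution over $\BC((z))$ of a system of linear equations with coefficients in $\BC(z)$, hence it is rational. Replacing $z$ by $z^{-1}$ in~\eqref{eq:intE} shows that $\Raff(z^{-1})^{-1}$ is a normalized solution too.
\end{proof}

\subsection{Type $A_1$}\label{ssec:A1}

Let $\fg=\ssl_2$ and $\lambda=n\varpi_1$, so that $V$ has spin $n/2$. It has a basis $v_0,\dots,v_n$ with
\[
fv_j=[j+1]v_{j+1},\qquad ev_j=[n-j+1]v_{j-1},\qquad Kv_j=q^{n-2j}v_j .
\]
Any $U$-linear operator on $V\otimes V$ equals $\sum_{a=0}^n r_a\pi_a$, where $\pi_a$ projects onto $L(2\lambda-a\alpha_1)$.

\begin{Proposition}[type $A_1$]\label{prop:sl2-aff}
An affinization of $V$ has either $\beta=\alpha_1$, or $\beta=2\alpha_1$ and $n=2$. In each case, $E$ and $F$ are unique up to scalars.
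\end{Proposition}

\begin{proof}
Write $\beta=k\alpha_1$. Since $c_{01}=-2/k$, we have $k\in\{1,2\}$. The operator $F$ commutes with $e$, so it is determined by $Fv_n$ and is a multiple of $e^k$. Likewise $E$ is a multiple of $f^k$. Both are nonzero, so $k\leq n$.

Let $k=2$ and $n\geq3$. Then $[e^2,f^2]$ is proportional to $K^2-K^{-2}$ on $V$. Evaluating on $v_0$ and $v_1$, we get for some constant $c$
\[
[2][n][n-1]=c\,[2n],\qquad [2][3][n-1][n-2]=c\,[2n-4].
\]
Hence $q^{n-2}+q^{2-n}=[3](q^n+q^{-n})$, that is, $(q+q^{-1})(q^{n+1}+q^{-n-1})=0$. This is impossible.
\end{proof}

Both cases occur, and their $R$-matrices are well known. Type $A_1^{(1)}$ gives the fused $R$-matrix~\cite{Ji1}:
\begin{equation}\label{eq:fused}
r_a(z)=\prod_{j=0}^{a-1}\frac{z-q^{2(n-j)}}{1-q^{2(n-j)}z}\qquad\text{for}\ 0\leq a\leq n .
\end{equation}
Type $A_2^{(2)}$ gives the Izergin--Korepin $R$-matrix~\cite{IK,Ji2}:
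\begin{equation}\label{eq:IK}
n=2,\qquad r_0(z)=1,\qquad r_1(z)=\frac{z-q^4}{1-q^4z},\qquad r_2(z)=\frac{z+q^6}{1+q^6z} .
\end{equation}

\section{Yang--Baxterization}\label{sec:baxter}

In this section, $\fg$ and $V$ are again arbitrary.

\subsection{Main result}

\begin{Definition}
A \emph{Yang--Baxterization} of $\sigma$ is a series $\hR(z)\in\End(V\otimes V)[[z]]$ which satisfies~\eqref{eq:YB} and $\hR(0)=\sigma$, and does not lie in $\BC[[z]]\cdot\sigma$.
\end{Definition}

\begin{Theorem}\label{thm:main}
The Yang--Baxterizations of $\sigma$ are exactly the series
\[
\hR(z)=\varphi(z)\Raff\bigl(z^d\bigr),
\]
where $\varphi(z)\in1+z\BC[[z]]$, $d\geq1$, and $\Raff(z)$ is the $R$-matrix of an affinization of $V$. In particular, $\sigma$ admits a Yang--Baxterization if and only if $V$ admits an affinization.
\end{Theorem}

Combined with Corollary~\ref{cor:rational}, this gives the following.

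\begin{Corollary}
Every normalized Yang--Baxterization of $\sigma$ is $U_q(\fg)$-invariant, is rational in $z$, and satisfies $\hR(z)\hR(z^{-1})=1$.
\end{Corollary}

\begin{Remark}
Let $\fg$ be of type $E_6$, $E_7$, or $E_8$, and let $\lambda$ be the highest root. By Remark~\ref{rem:table}, an affinization of $L(\lambda)$ would be a fundamental module over the untwisted quantum affine algebra. That module restricts to $L(\lambda)\oplus L(0)$, as a special case of~\cite{Na}. Hence the braiding on the adjoint representation has no Yang--Baxterization in these types, not even a formal one.
\end{Remark}

\subsection{Construction of the affine generators}

Let $\hR(z)$ be a Yang--Baxterization, and abbreviate $t_{y,x}(z)=t_{y,x}(\hR(z))$ and $\bt_{y,x}(z)=\bt_{y,x}(\hR(z))$. Let $c$ run through a weight basis of $V$, and $c^*$ through the dual basis. Insert $x$ into the first input of~\eqref{eq:YB} and pair the third output with $y$. This gives
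\begin{equation}\label{eq:cop1}
\hR(z)\sum_c t_{c^*,x}(w)\otimes t_{y,c}(zw)=\sum_c t_{c^*,x}(zw)\otimes t_{y,c}(w)\ \hR(z).
\end{equation}
Using instead the third input and the first output, and then interchanging $z$ and $w$, we get
\begin{equation}\label{eq:cop2}
\hR(z)\sum_c \bt_{y,c}(zw)\otimes \bt_{c^*,x}(w)=\sum_c \bt_{y,c}(w)\otimes \bt_{c^*,x}(zw)\ \hR(z).
\end{equation}

\begin{Lemma}\label{lem:invariant}
The series $\hR(z)$ commutes with the action of $U$.
\end{Lemma}

\begin{proof}
At $w=0$, the two sums in~\eqref{eq:cop1} coincide, so their common value commutes with $\hR(z)$. The same holds for~\eqref{eq:cop2}. We evaluate these sums by Lemma~\ref{lem:triangular}, with $|x|=\nu$.

If $|y|=\nu$, then both equal $y(x)\,\sK_\nu\otimes\sK_\nu$. If $|y|=\nu+\alpha_i$ in~\eqref{eq:cop1}, or $|y|=\nu-\alpha_i$ in~\eqref{eq:cop2}, then they equal respectively
\[
\theta_i\,y(e_ix)\,\Delta(f_i)(\sK_\nu\otimes\sK_\nu),\qquad \theta_i\,y(f_ix)\,\Delta(e_i)(\sK_\nu\otimes\sK_\nu).
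\]
The scalar factors are nonzero for suitable $x$, $y$. Together with~\eqref{eq:KK}, this shows that $\hR(z)$ commutes with $\Delta(K_i)$, $\Delta(f_i)$, and $\Delta(e_i)$.
\end{proof}

In particular, $v_0\otimes v_0$ is an eigenvector of $\hR(z)$. After dividing by its eigenvalue $\varphi(z)$, we may assume that $\hR(z)$ is normalized. Write
\[
\hR(z)=\sigma+z^d\rho+O\bigl(z^{d+1}\bigr)\qquad\text{with}\quad d\geq 1,\quad \rho\neq0 .
\]
Then $\rho$ is $U$-linear and kills $v_0\otimes v_0$. Let $\beta$, $F_{y,x}$, $E_{y,x}$ be given by Proposition~\ref{prop:extremal} for $X=\rho$, and set $\kappa=q^{(\beta,\lambda)}$. Note that $\kappa^2\neq1$.

\begin{Lemma}\label{lem:intertwine}
Every $F=F_{y,x}$ satisfies~\eqref{eq:intF}, and every $E=E_{y,x}$ satisfies~\eqref{eq:intE}.
\end{Lemma}

\begin{proof}
Let $|x|-|y|=\beta$ and $t=t_{y,x}(\rho)$. The coefficient of $w^d$ in~\eqref{eq:cop1} involves the sums
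\[
\sum_c t_{c^*,x}(\rho)\otimes t_{y,c}(\sigma),\qquad \sum_c t_{c^*,x}(\sigma)\otimes t_{y,c}(\rho).
\]
By Lemma~\ref{lem:triangular}\,(a), only $|c|\leq|y|$ contribute to the first sum, and the terms with $|c|<|y|$ vanish by the maximality of $\beta$. So it equals $t\otimes\sK_{|y|}$. Similarly, only $|c|=|x|$ contribute to the second sum, which equals $\sK_{|x|}\otimes t$. Therefore,
\[
\hR(z)\bigl(t\otimes\sK_{|y|}+z^d\,\sK_{|x|}\otimes t\bigr)=\bigl(z^d\,t\otimes\sK_{|y|}+\sK_{|x|}\otimes t\bigr)\hR(z).
\]
Multiplying on the left by $\sK_{|x|}^{-1}\otimes\sK_{|x|}^{-1}$, which commutes with $\hR(z)$, we obtain~\eqref{eq:intF}.

Now let $|x|-|y|=-\beta$ and $\bt=\bt_{y,x}(\rho)$. For the same reasons, the coefficient of $w^d$ in~\eqref{eq:cop2} is
\[
\hR(z)\bigl(z^d\,\bt\otimes\sK_{|x|}+\sK_{|y|}\otimes\bt\,\bigr)=\bigl(\bt\otimes\sK_{|x|}+z^d\,\sK_{|y|}\otimes\bt\,\bigr)\hR(z).
\]
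Multiplying on the right by $\sK_{|x|}^{-1}\otimes\sK_{|x|}^{-1}$, we obtain~\eqref{eq:intE}.
\end{proof}

Fix a nonzero operator $F$ among the $F_{y,x}$. It has weight $\beta$, so $Fv_0=0$. The next step finds a partner for it.

\begin{Lemma}\label{lem:partner}
One of the operators $E=E_{y,x}$ satisfies $FEv_0\neq0$.
\end{Lemma}

\begin{proof}
The coefficient of $z^d$ in~\eqref{eq:intF} is
\[
\rho\,(F\otimes K_\beta)+\sigma\,(1\otimes F)=(F\otimes K_\beta)\,\sigma+(1\otimes F)\,\rho .
\]
Apply it to $v_0\otimes x$. By~\eqref{eq:sigma-top} and $\sK_\lambda F=\kappa^{-1}F\sK_\lambda$, we get
\begin{equation}\label{eq:key}
(1\otimes F)\,\rho\,(v_0\otimes x)=\bigl(\kappa^{-1}-\kappa\bigr)\,F\sK_\lambda x\otimes v_0 .
\end{equation}
Choose $x$, $y$ with $y(Fx)\neq0$, so that $|x|-|y|=-\beta$. Applying $y\otimes1$ to~\eqref{eq:key} gives $F\,\bt_{y,x}(\rho)v_0\neq0$.
\end{proof}

\begin{Lemma}\label{lem:commutator}
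For this $E$, the commutator $[E,F]$ is a nonzero multiple of $K_\beta-K_\beta^{-1}$.
\end{Lemma}

\begin{proof}
Set $Y=[E,F]$. It preserves weights, and $Yv_0=av_0$ with $a\neq0$ by Lemma~\ref{lem:partner}. The operators $K_\beta^{-1}\otimes E$ and $F\otimes K_\beta$ commute. Hence the commutator of the two brackets on the left-hand sides of~\eqref{eq:intE} and~\eqref{eq:intF} is $z^d\bigl(Y\otimes K_\beta+K_\beta^{-1}\otimes Y\bigr)$, and the same is true on the right-hand sides.

Thus $Y\otimes K_\beta+K_\beta^{-1}\otimes Y$ commutes with $\hR(z)$, and in particular with $\sigma$. Evaluating on $v_0\otimes V$ by~\eqref{eq:sigma-top}, we find
\[
aK_\beta+\kappa^{-1}Y=\kappa Y+aK_\beta^{-1}.
\]
Since $\kappa\neq\kappa^{-1}$, the claim follows.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Keep the above notation, and put $\alpha_0=-\beta$, $K_0=K_\beta^{-1}$, $e_0=E$, $f_0=F$. By Lemma~\ref{lem:commutator}, we may rescale $E$ so that $[e_0,f_0]=(K_0-K_0^{-1})/(q_0-q_0^{-1})$. In view of Proposition~\ref{prop:extremal}\,(a),\,(b), all relations~\eqref{eq:DJ} now hold on $V$.

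In particular, $V$ is a finite-dimensional $U_{q_0}(\ssl_2)$-module via $e_0$, $f_0$, $K_0$. So every eigenvalue $q^{-(\beta,\nu)}$ of $K_0$ lies in $\pm q_0^{\BZ}$. As $q$ is not a root of unity, $2(\beta,\nu)/(\beta,\beta)\in\BZ$ for all weights $\nu$ of $V$. Each $\alpha_i$ is a difference of two such weights, hence $c_{0i}\in\BZ$. We also have $c_{i0}\in\BZ$ because $\beta\in Q$, and $c_{0i},c_{i0}\leq0$ for $i\neq 0$ because $\beta$ is dominant. Thus $\hat C_\beta$ is a generalized Cartan matrix.

For $i\neq j$, apply Lemma~\ref{lem:ad} to the triple $(e_i,f_i,K_i)$ with $T=f_j$, and to the triple $(f_i,e_i,K_i^{-1})$ with $T=e_j$. This gives the quantum Serre relations. So $(\beta,E,F)$ is an affinization, and $\hR(z)=\Raff(z^d)$ by Lemma~\ref{lem:intertwine} and Proposition~\ref{prop:unique}.

Conversely, $\varphi(z)\Raff(z^d)$ satisfies~\eqref{eq:YB} and has constant term $\sigma$ by Theorem~\ref{thm:exist}. If it were a scalar multiple of $\sigma$, then $\Raff(z)=\sigma$, and~\eqref{eq:key} would hold with $\rho=0$. This would force $F=0$, contrary to~\eqref{eq:DJ}.
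\end{proof}

\section{Regular $R$-matrices}\label{sec:regular}

We finally turn to solutions which are not assumed to be related to $\sigma$. In this section, \emph{$q$ is either transcendental, or positive and different from $1$}.

\subsection{Classification}

\begin{Definition}
A \emph{regular $R$-matrix} on $V$ is a normalized series $\hR(u)\in\End_U(V\otimes V)[[u]]$ with $\hR(0)=1$ and
\begin{equation}\label{eq:YB-add}
\hR_{12}(u)\hR_{23}(u+u')\hR_{12}(u')=\hR_{23}(u')\hR_{12}(u+u')\hR_{23}(u).
\end{equation}
\end{Definition}

\begin{Theorem}\label{thm:mf}
Let $\lambda=n\varpi_i$, and suppose that $V\otimes V$ is multiplicity-free. Let $\hR(u)$ be a regular $R$-matrix whose eigenvalue on $L(2\lambda-\alpha_i)$ is not identically $1$. Then $\hR(u)=\Raff(e^{\gamma u})$ for some affinization of $V$ and some $\gamma\in\BC^\times$.
\end{Theorem}

For $\fg=\ssl_2$ and $n\geq2$, there is also Baxter's Temperley--Lieb solution~\cite{Ba} of~\eqref{eq:YB}, cf.~\cite{By}. In the notation of Section~\ref{ssec:A1}, it is
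\begin{equation}\label{eq:TL}
r_0(z)=\dots=r_{n-1}(z)=1,\qquad r_n(z)=\frac{z-b^2}{1-b^2z},\qquad\text{where}\quad b+b^{-1}=[n+1].
\end{equation}

\begin{Theorem}[type $A_1$]\label{thm:sl2}
Let $\fg=\ssl_2$ and $n\geq1$. Every regular $R$-matrix $\hR(u)\neq1$ on $V=L(n\varpi_1)$ is obtained from one of~\eqref{eq:fused},~\eqref{eq:IK},~\eqref{eq:TL} by substituting $z=e^{\gamma u}$ with $\gamma\in\BC^\times$.
\end{Theorem}

\begin{Remark}
It was left open in~\cite[Section~2.3]{By} whether one can have $r_0=\dots=r_{m-1}\neq r_m$ with $1<m<n$. For the values of $q$ considered here, Theorem~\ref{thm:sl2} shows that one cannot.
\end{Remark}

\subsection{Proofs}

Both theorems are algebraic statements about formal series. An automorphism of $\BC$ takes any transcendental number to a positive one, so we may assume that $q>0$. Then $V$ has a positive definite Hermitian form with $e_i^*=f_iK_i$ and $K_i^*=K_i$, see~\cite[Section~10.1]{CP}. The weight spaces are orthogonal, and the projectors $\pi_\mu$ onto the components $L(\mu)\subset V\otimes V$ are orthogonal for the product form.

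Write $\hR(u)=\sum_\mu r_\mu(u)\pi_\mu$ and $\sigma=\sum_\mu\sigma_\mu\pi_\mu$. Setting $u'=-u$ in~\eqref{eq:YB-add} shows that $Y=\hR(u)\hR(-u)$ satisfies $Y_{12}=Y_{23}$. So $Y$ is a scalar, and the normalization gives
\begin{equation}\label{eq:unitary}
r_\mu(u)r_\mu(-u)=1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:mf}]
By Theorem~\ref{thm:main}, it suffices to show that $\hR(u)$ is a rational function of some $z=e^{\gamma u}$, with value $\sigma$ at $z=0$. Let $r=r_{2\lambda-\alpha_i}$, $p=q^{(\lambda,\alpha_i)}$, $s=p+p^{-1}$, and $f=f_i$. Set $A(u)=A(\hR(u))$ and $B(u)=t_{v_0^*,fv_0}(\hR(u))$. By~\eqref{eq:tf}, $A(u)$ commutes with $f_j$ for $j\neq i$, and
\begin{equation}\label{eq:B}
B(u)K_i^{-1}=p^{-1}fA(u)-A(u)f .
\end{equation}

\emph{Step 1: a Riccati equation.} Pair the last two outputs of~\eqref{eq:YB-add} with $v_0^*\otimes v_0^*$. Inserting $v_0\otimes v_0$ into the first two inputs shows that all coefficients of $A(u)$ commute. Inserting the singular vector $v_0\otimes fv_0-p\,fv_0\otimes v_0$ and using~\eqref{eq:B} gives
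\begin{gather*}
r(u')\,\Omega(u,u+u')=\Omega(u+u',u),\qquad\text{where}\\
\Omega(u_1,u_2)=sA(u_1)fA(u_2)-A(u_1)A(u_2)f-fA(u_1)A(u_2).
\end{gather*}
Differentiate in $u'$ at $u'=0$. Denoting derivatives by a dot and setting $h=\dot r(0)$, we get
\begin{equation}\label{eq:ODE}
s\bigl(\dot AfA-Af\dot A\bigr)=h\bigl(sAfA-A^2f-fA^2\bigr).
\end{equation}
We have $A(u)v_0=v_0$ and $A(u)fv_0=s^{-1}(1-r(u))fv_0$. If $h=0$, then~\eqref{eq:ODE} applied to $v_0$ would give $r=1$. Hence $h\neq0$. Put $\gamma=-h(p-p^{-1})/s$ and $z=e^{\gamma u}$.

Decompose each $V[\nu]$ into joint generalized eigenspaces of the coefficients of $A(u)$, with eigenvalues $\chi\in\BC[[u]]$. If $\nu\neq\lambda$, then $V[\nu]=\sum_jf_jV[\nu+\alpha_j]$. So for each $\chi$, some $f_j$ has a nonzero block from a $\psi$-eigenspace of $V[\nu+\alpha_j]$ to the $\chi$-eigenspace of $V[\nu]$. If $j\neq i$, then $\chi=\psi$. If $j=i$, then this block of~\eqref{eq:ODE} yields
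\[
s\bigl(\dot\chi\psi-\chi\dot\psi\bigr)=h\bigl(s\chi\psi-\chi^2-\psi^2\bigr).
\]
For $\psi\neq0$, the ratio $\phi=\chi/\psi$ thus satisfies $\dot\phi=-\frac hs(\phi-p)(\phi-p^{-1})$, so that
\begin{equation}\label{eq:phi}
\phi=p,\qquad\text{or}\qquad\phi=p^{-1},\qquad\text{or}\qquad\phi=\frac{p-Cp^{-1}z}{1-Cz}\quad\text{with}\ C\in\BC^\times .
\end{equation}
By descending induction on $\nu$, every $\chi$ is a nonzero rational function of $z$, finite at $z=0$ and $z=\infty$.

\emph{Step 2: the limits.} We prove by descending induction on $\mu$ that $r_\mu$ is rational in $z$ with $r_\mu|_{z=0}=\sigma_\mu$. By~\eqref{eq:unitary}, this also gives $r_\mu|_{z=\infty}=\sigma_\mu^{-1}$. The case $\mu=2\lambda$ is clear. Let $\mu<2\lambda$, $\nu=\mu-\lambda$, and $k=q^{(\lambda,\lambda-\nu)}$.

The restriction of $A(u)$ to $V[\nu']$ only involves the $r_{\mu'}$ with $\mu'\geq\lambda+\nu'$. By Lemma~\ref{lem:triangular}\,(d) and the induction hypothesis, its restriction to each $V[\nu+\alpha_j]$ equals $\sK_\lambda$ at $z=0$ and $\sK_\lambda^{-1}$ at $z=\infty$. Now~\eqref{eq:phi} shows that every eigenvalue $\chi$ on $V[\nu]$ satisfies
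\begin{equation}\label{eq:alternative}
\chi|_{z=0}=k\qquad\text{or}\qquad\chi|_{z=\infty}=k^{-1}.
\end{equation}

Let $N$ be the restriction of $A(\pi_\mu)$ to $V[\nu]$, and let $\xi=v_0\otimes x+\dots+x'\otimes v_0$ be a highest weight vector of $L(\mu)$, of norm one. Then $x\neq0$. Lemma~\ref{lem:triangular}\,(d), applied to $\sigma^{-1}\xi=\sigma_\mu^{-1}\xi$, gives $x'=\sigma_\mu k^{-1}x$. Hence $N$ is a nonzero multiple of the orthogonal projector onto $\BC x$, and $\tr N\neq0$.

The trace of $A(u)$ on $V[\nu]$ is rational in $z$ and finite at $z=0,\infty$, so the same is true for $r_\mu$. On $V[\nu]$, we then have
\[
A|_{z=0}=k+\bigl(r_\mu|_{z=0}-\sigma_\mu\bigr)N,\qquad A|_{z=\infty}=k^{-1}+\bigl(r_\mu|_{z=\infty}-\sigma_\mu^{-1}\bigr)N .
\]
By~\eqref{eq:unitary}, the two coefficients of $N$ are either both zero or both nonzero. In the latter case, $\BC x$ is an eigenspace of $A|_{z=0}$, hence is stable under $A(u)$. The eigenvalue on this line violates~\eqref{eq:alternative}. So both coefficients vanish, which completes the induction.
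\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sl2}]
Write $\hR(u)=\sum_ar_a(u)\pi_a$, and let $m\geq1$ be minimal with $r_m\neq1$. If $m=1$, the result follows from Theorem~\ref{thm:mf} and Proposition~\ref{prop:sl2-aff}. So let $m\geq2$, and put $\delta(u)=\hR(u)-1$ and $g(u)=r_m(u)-1$. Note that $\delta(u)$ kills $v_i\otimes v_j$ for $i+j<m$. We write $X^{i,j}_{k,l}$ for the coefficient of $v_k\otimes v_l$ in $X(v_i\otimes v_j)$.

On the span of the $v_i\otimes v_{m-i}$, the projector $\pi_m$ has rank one, so $(\pi_m)^{j,m-j}_{i,m-i}=\xi_i\eta_j$. The relations $\Delta(e)\pi_m=0$ and $\pi_m\Delta(f)=0$ in this weight read
\[
[n-i]\,\xi_{i+1}=-q^{n-2i}[n-m+i+1]\,\xi_i,\qquad [i+1]\,\eta_{i+1}=-q^{n-2m+2i+2}[m-i]\,\eta_i .
\]
Thus all $\xi_i$, $\eta_i$ are nonzero, and the same holds for $\pi_{m+1}$ if $m<n$. The diagonal entries $\omega_i=\xi_i\eta_i$ are positive, and
\begin{equation}\label{eq:omega}
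\frac{\omega_1\omega_{m-1}}{\omega_0\omega_m}=\biggl(\frac{[m][n-m+1]}{[n]}\biggr)^{2}=\biggl(1+\frac{[m-1][n-m]}{[n]}\biggr)^{2}.
\end{equation}

For $l\in\{0,1\}$, take the diagonal entry of~\eqref{eq:YB-add} at $v_m\otimes v_0\otimes v_l$. Since $\delta_{23}$ kills this vector and its dual covector, we obtain
\begin{equation}\label{eq:diag}
r_m(u+u')-r_m(u)r_m(u')=g(u)g(u')S_l(u+u'),
\end{equation}
where
\[
S_0(u)=\omega_0\omega_m\,g(u),\qquad S_1(u)=\omega_0\,\delta(u)^{m,1}_{m,1}+\omega_1\omega_{m-1}\,g(u).
\]
As $g\neq0$, it follows that $S_0=S_1$.

Suppose that $m<n$. The entry of~\eqref{eq:YB-add} from $v_0\otimes v_0\otimes v_{m+1}$ to $v_m\otimes v_0\otimes v_1$ gives
\[
g(u)\,\delta(u+u')^{0,m+1}_{m,1}=g(u+u')\,\delta(u)^{0,m+1}_{m,1}.
\]
The corresponding entry of $\pi_{m+1}$ is nonzero, so $r_{m+1}-1=\epsilon g$ for a constant $\epsilon$. Applying~\eqref{eq:unitary} to both $r_m$ and $r_{m+1}$, we get $\epsilon(1-\epsilon)g(u)g(-u)=0$, so $\epsilon\in\{0,1\}$. Therefore $\delta(u)^{m,1}_{m,1}=Pg(u)$, where $P\geq0$ is a diagonal entry of the orthogonal projector $\pi_m+\epsilon\pi_{m+1}$. Now $S_0=S_1$ implies $\omega_1\omega_{m-1}\leq\omega_0\omega_m$. This contradicts~\eqref{eq:omega}, as $1<m<n$.

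Hence $m=n$. Differentiating~\eqref{eq:diag} with $l=0$ in $u'$ at $u'=0$, we find
\[
\dot g=\dot g(0)\bigl(1+g+\omega_0\omega_n\,g^2\bigr),\qquad g(0)=0 .
\]
So $g$ is determined by $\dot g(0)$, which must be nonzero. Since $[n+1]>2$, we have $b^2\neq1$, and every nonzero value of $\dot g(0)$ is realized by~\eqref{eq:TL} with $z=e^{\gamma u}$. This completes the proof.
\end{proof}

\begin{thebibliography}{99}\itemsep=0pt
\bibitem{Ba} Baxter R.J., The inversion relation method for some two-dimensional exactly solved models in lattice statistics, \emph{J. Stat. Phys.} \textbf{28} (1982), 1--41.
\bibitem{Bo} Bowman J., Irreducible modules for the quantum affine algebra $U_q(\fg)$ and its Borel subalgebra $U_q(\fg)^{\geq0}$, \emph{J. Algebra} \textbf{316} (2007), 231--253.
\bibitem{By} Bytsko A.G., On higher spin $U_q(sl_2)$-invariant $R$-matrices, \emph{St. Petersburg Math. J.} \textbf{17} (2006), 393--408, arXiv:math/0412482.
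\bibitem{CP} Chari V., Pressley A., \emph{A guide to quantum groups}, Cambridge University Press, 1994.
\bibitem{DGZ} Delius G.W., Gould M.D., Zhang Y.-Z., On the construction of trigonometric solutions of the Yang--Baxter equation, \emph{Nuclear Phys. B} \textbf{432} (1994), 377--403.
\bibitem{DF} Ding J., Frenkel I.B., Isomorphism of two realizations of quantum affine algebra $U_q(\widehat{\mathfrak{gl}}(n))$, \emph{Comm. Math. Phys.} \textbf{156} (1993), 277--300.
\bibitem{Dr} Drinfeld V.G., Quantum groups, in \emph{Proceedings of the ICM (Berkeley, 1986)}, Amer. Math. Soc., 1987, 798--820.
\bibitem{FRT} Faddeev L.D., Reshetikhin N.Yu., Takhtajan L.A., Quantization of Lie groups and Lie algebras, \emph{Leningrad Math. J.} \textbf{1} (1990), 193--225.
\bibitem{FR} Frenkel I.B., Reshetikhin N.Yu., Quantum affine algebras and holonomic difference equations, \emph{Comm. Math. Phys.} \textbf{146} (1992), 1--60.
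\bibitem{GWX} Ge M.-L., Wu Y.-S., Xue K., Explicit trigonometric Yang--Baxterization, \emph{Internat. J. Modern Phys. A} \textbf{6} (1991), 3735--3779.
\bibitem{IK} Izergin A.G., Korepin V.E., The inverse scattering method approach to the quantum Shabat--Mikhailov model, \emph{Comm. Math. Phys.} \textbf{79} (1981), 303--316.
\bibitem{Ja} Jantzen J.C., \emph{Lectures on quantum groups}, Amer. Math. Soc., 1996.
\bibitem{Ji1} Jimbo M., A $q$-difference analogue of $U(\fg)$ and the Yang--Baxter equation, \emph{Lett. Math. Phys.} \textbf{10} (1985), 63--69.
\bibitem{Ji2} Jimbo M., Quantum $R$ matrix for the generalized Toda system, \emph{Comm. Math. Phys.} \textbf{102} (1986), 537--547.
\bibitem{Jo} Jones V.F.R., Baxterization, \emph{Internat. J. Modern Phys. B} \textbf{4} (1990), 701--713.
\bibitem{Ka} Kac V.G., \emph{Infinite-dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.
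\bibitem{Ke} Kennedy T., Solutions of the Yang--Baxter equation for isotropic quantum spin chains, \emph{J. Phys. A} \textbf{25} (1992), 2809--2817.
\bibitem{Lu} Lusztig G., \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem{MT} Martin I., Tsymbaliuk A., Two-parameter quantum groups and $R$-matrices: classical types, \emph{SIGMA} \textbf{21} (2025), 064, arXiv:2407.01450.
\bibitem{Na} Nakajima H., $t$-analogs of $q$-characters of Kirillov--Reshetikhin modules of quantum affine algebras, \emph{Represent. Theory} \textbf{7} (2003), 259--274.
\bibitem{SSI} Sanatani M., Shiraishi N., Ishii F., A simple necessary and sufficient condition for Yang--Baxter integrability, arXiv:2607.29660.
\bibitem{Ta} Tanisaki T., Characters of integrable highest weight modules over a quantum group, arXiv:1506.00826.
\bibitem{ZGB} Zhang R.B., Gould M.D., Bracken A.J., From representations of the braid group to solutions of the Yang--Baxter equation, \emph{Nuclear Phys. B} \textbf{354} (1991), 625--652.
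\end{thebibliography}

\end{document}
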